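\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\pa}{\partial}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}

\title[Unique continuation from hypersurfaces]{Unique continuation from
hypersurfaces for quasimodes of integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We ask whether a high-frequency eigenfunction (or quasimode) of an
integrable operator on the torus can be small along a fixed hypersurface.
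For the Laplacian and a curved hypersurface, Bourgain and Rudnick
conjectured that it cannot, and proved this in dimensions two and three.
We prove their lower bound in every dimension for almost every member of
any sufficiently rich finite-dimensional family of hypersurfaces, for
instance for almost every algebraic hypersurface of large degree. The bound
is uniform over all eigenfunctions, and extends to $o(h^2)$ quasimodes of
convex integrable Hamiltonians with a potential. In dimension two, we prove
the conjecture of Bourgain and Rudnick on nodal intersections, for every
curved arc. The main tools are a separation property of chords of lattice
circles, and an iteration of Pisier's inequality for $p$-orthogonal sums.
\end{abstract}

\maketitle

\section{Introduction}

How small can an eigenfunction be on a prescribed set as the eigenvalue
tends to infinity? When the classical flow is completely integrable, the
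propagation of singularities says little, since an orbit may avoid a large
part of an invariant torus. Wunsch \cite{Wunsch} showed that there is
nevertheless a unique continuation principle: on a quasi-convex invariant
torus, the principal symbol of a Lagrangian quasimode of order
$h^{2+\delta}$ cannot vanish on an open set. Quantitative estimates from
open sets were obtained in \cite{AM,AFM}; see \cite{BurqZhu} for the
question of sets of positive measure. This paper concerns the next case,
that of a hypersurface, which has measure zero. We observe only the values
of the quasimode there, and not its normal derivative.

We work in action-angle variables, that is, in the model to which the
analysis of \cite{Wunsch} is reduced. Let $\torus^n=\RR^n/(2\pi\ZZ)^n$,
$n\geq2$, and
$$
P=H(hD)+h^2V(x),\qquad D=-i\pa_x.
$$
We assume that
\begin{enumerate}[label=(\Alph*)]
\item\label{hypA} $H\in C^\infty(\RR^n;\RR)$, its Hessian lies between two
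positive multiples of the identity, and $\min H<0$;
\item\label{hypB} $V\in C^\infty(\torus^n;\RR)$.
\end{enumerate}
These hypotheses cover Schr\"odinger operators on all flat tori. If
$H=\abs{\xi}^2-1$ and $V=0$, the solutions of $Pu=0$ are the eigenfunctions
$\Delta u=\lambda^2u$, $\lambda=1/h$, of the non-negative Laplacian.
Unlabeled norms of functions are taken in $L^2(\torus^n)$, for the
normalized measure.

We shall use the following result of Anantharaman and Maci\`a, in the form
given to it by Anantharaman, Fermanian-Kammerer and Maci\`a.\footnote{They
prove that $\norm{v}^2\leq C\int_0^1\norm{e^{-itP/h^2}v}^2_{L^2(\ocal)}\,dt$
for $v=\chi(hD)u$, $\chi\in C_c^\infty$, and $h$ small. The stationary form
follows from Duhamel's formula and the ellipticity of $P$ away from $H=0$.}

\begin{theorem}[\cite{AM,AFM}]\label{thm:open}
Assume \ref{hypA} and \ref{hypB}. For each nonempty open set
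$\ocal\subset\torus^n$ there are $C,h_0>0$ such that
$$
\norm{u}\leq C\big(\norm{u}_{L^2(\ocal)}+h^{-2}\norm{Pu}\big),
\qquad u\in H^2(\torus^n),\quad h<h_0.
$$
\end{theorem}

One cannot replace $\ocal$ by an arbitrary hypersurface, as the
eigenfunctions $\sin kx_n$ show. Bourgain and Rudnick \cite{BR12}
conjectured that if $\Sigma$ is real analytic, with nowhere vanishing
Gauss--Kronecker curvature, then
\begin{equation}\label{BR}
c\norm{u}\leq\norm{u}_{L^2(\Sigma)}\leq C\norm{u}
\end{equation}
for all Laplace eigenfunctions of large eigenvalue. They proved this for
$n=2,3$. In all dimensions they showed that such an eigenfunction does not
vanish identically on $\Sigma$ \cite{BR11}. The upper bound in \eqref{BR}
has recently been proved for all $n$ by Gao, Zhang and Zhang \cite{GZZ}.
Burq, Germain, Sorella and Zhu \cite{BGSZ} prove analogous inequalities for
measures that are sufficiently regular or have sufficient Fourier decay, and
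Hezari and Rivi\`ere \cite{HR} treat density-one subsequences of a fixed
eigenbasis. To our knowledge, the lower bound in \eqref{BR} has not been
proved for any hypersurface when $n\geq4$.

In dimension two Bourgain and Rudnick made a finer conjecture \cite{BR15}: a
real eigenfunction has at least $c\lambda$ zeros on any fixed curved arc.
They proved this up to a power of the largest number of lattice points on an
arc of length $\sqrt\lambda$ of the circle of radius $\lambda$. That number
is $O(\log\lambda)$, and its boundedness is a well-known open problem. Our
first result proves the conjecture without bounding it.

\begin{theorem}\label{thm:nodal}
Let $\gamma:[0,\ell]\to\torus^2$ be a smooth unit-speed curve with nowhere
vanishing curvature. There are $C,c,\lambda_0>0$ such that for every nonzero
solution of $\Delta u=\lambda^2u$:
\begin{enumerate}
\item $\norm{u\circ\gamma}_{L^4(0,\ell)}\leq C\norm{u}$.
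\item If $u$ is real and $\lambda\geq\lambda_0$, then $u\circ\gamma$ changes
sign at least $c\lambda$ times.
\end{enumerate}
\end{theorem}

By passing to a subarc, the second part applies to every smooth curve that
is not a straight segment. For analytic curved arcs the number of zeros is
$O(\lambda)$ \cite{BR12}, so the order $\lambda$ is exact.

We now return to arbitrary dimension, and allow the hypersurface to move in a
family. The question is local, so we consider graphs
$$
\Sigma_s=\{(y,F(y,s)):y\in U\},\qquad s\in S,
$$
where $U\subset\RR^{n-1}$ and $S\subset\RR^m$ are open and $F$ is smooth.
Functions on $\torus^n$ are viewed as periodic functions on $\RR^n$. Our
hypothesis on the family involves an integer $d$:
\begin{enumerate}[resume,label=(\Alph*)]
\item\label{hypC} For each $(y,s)\in U\times S$, every polynomial of degree
at most $d$ is the Taylor polynomial of order $d$ at $y$ of
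$\tau\cdot\pa_sF(\cdot,s)$ for some $\tau\in\RR^m$.
\end{enumerate}
For example, we may add to any given smooth function an arbitrary polynomial
of degree at most $d$. The following is our main theorem.

\begin{theorem}\label{thm:main}
For every $n\geq2$ and $N\geq1$ there is an integer $d=d(n,N)$ with the
following property. Assume \ref{hypA} and \ref{hypC}. Then there is a set
$\ecal\subset S$ of Hausdorff dimension at most $m-N$ such that, for every
$s\notin\ecal$, every nonempty open $\Gamma\subset\Sigma_s$ and every $V$
satisfying \ref{hypB}, there are $C,h_0>0$ with
\begin{equation}\label{main}
\norm{u}\leq C\big(\norm{u}_{L^2(\Gamma)}+h^{-2}\norm{Pu}\big),
\qquad u\in H^2(\torus^n),\quad h<h_0.
\end{equation}
\end{theorem}

\begin{remark}
The exceptional set does not depend on $u$. This is the substance of the
theorem, since on $\torus^n$ an eigenspace may have dimension of order
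$\lambda^{n-2}$. The factor $h^{-2}$ cannot be improved: for the Laplacian,
the functions $\phi(x_1)e^{ikx_n}$ are $O(h^2)$ quasimodes, and they may
vanish on a small $\Gamma$.

The obstacle to \eqref{main} is that a wave crossing $\Gamma$ might cancel
there against its mirror image. As in the theory of quantum ergodic
restriction \cite{TZ}, the cross term is a Fourier integral operator, which
here is compressed to two sets of lattice points. Its entries have size
$\lambda^{-(n-1)/2}$, so the Hilbert--Schmidt bound for its norm is
$\lambda^{(n-3)/2}$, which is useless for $n\geq4$. We estimate its Schatten
norms on average over $s$, using an inequality of Pisier \cite{Pisier}. One
application of that inequality gains only a fixed small power of $\lambda$,
however large the Schatten exponent. But the same gain recurs each time the
exponent is doubled, and finitely many doublings overcome the dimension of
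the eigenspace.
\end{remark}

Near a point where $\pa_{x_n}q\neq0$, the zero set of a polynomial $q$ is a
graph. Adding a small multiple of a polynomial $r(y)$ to $q$ moves this graph
at the rate $-r/\pa_{x_n}q$. Thus algebraic hypersurfaces of large degree
satisfy \ref{hypC} in countably many charts, and we obtain:

\begin{corollary}
Let $d\geq d(n,N)$. For all real polynomials $q$ of degree at most $d$ on
$\RR^n$, outside a set of Hausdorff codimension at least $N$, the lower bound
in \eqref{BR} holds for large $\lambda$ on every nonempty open subset of
$\{q=0,\ \nabla q\neq0\}$.
\end{corollary}

\begin{remark}
Together with \cite{GZZ}, this gives both halves of \eqref{BR} on the curved
pieces of almost every algebraic hypersurface of large degree, in every
dimension. We do not prove the conjecture for \emph{every} curved
hypersurface. In particular, our method does not decide the case of a round
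sphere in $\torus^4$.
\end{remark}

\section{Proof of the nodal intersection bound}

In this section $\acal=\{k\in\ZZ^2:\abs{k}=\lambda\}$, and we may assume that
$\lambda$ is large. We use three classical facts. First,
$\#\acal=O(\lambda^\epsilon)$ for all $\epsilon>0$. Second, an arc of length
$c\lambda^{1/3}$ contains at most two points of $\acal$ \cite{Jarnik}. Hence
$\acal$ splits into \emph{classes} of one or two points, in such a way that
$\abs{k-l}\leq\lambda^{1/4}$ exactly when $k$ and $l$ are in the same class.
Third, by van der Corput's lemma,
\begin{equation}\label{vdc}
\Big|\int_0^\ell b(t)e^{iv\cdot\gamma(t)}\,dt\Big|
\leq C\norm{b}_{C^1}(1+\abs{v})^{-1/2}.
\end{equation}

The new ingredient is that long chords cannot accumulate. Its proof uses
common divisors in $\ZZ[i]$, in the spirit of Cilleruelo and C\'ordoba
\cite{CC}, but applies them to the directions of chords.

\begin{lemma}\label{lem:chords}
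Let $\rho=\lambda^{1/1000}$. A disc of radius $\rho$ contains $k-l$ for at
most $120$ pairs $(k,l)\in\acal^2$ with $\lambda^{1/4}<\abs{k-l}\leq\lambda$.
\end{lemma}

\begin{proof}
Write each such chord as $v=k-l=gp$, with $g$ a positive integer and
$p\in\ZZ^2$ primitive.

First fix $p$. Then $k\cdot p/\abs{p}=\abs{v}/2$ lies in a subinterval of
$[0,\lambda/2]$ of length $\rho$. This confines $k$ to two arcs of length at
most $2\rho$, so there are at most four choices of $k$. Since $l$ is the
reflection of $k$ in $p^\perp$, each $p$ arises from at most four pairs.

Now let $v=gp$ and $v'=g'p'$ with $p\neq p'$. We cannot have $p'=-p$, as the
chords are long and close to each other. Therefore
$$
1\leq\abs{p\wedge p'}=\frac{\abs{v\wedge(v'-v)}}{gg'}
\leq\frac{2\rho\abs{p}\abs{p'}}{\abs{v'}},
$$
and so $\abs{p}\abs{p'}\geq\lambda^{1/5}$. Thus all but at most one of the
vectors $p$ satisfy $\abs{p}\geq\lambda^{1/10}$.

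Identify $\ZZ^2$ with $\ZZ[i]$. The vector $k+l$ is orthogonal to $p$, hence
is an integer multiple of $ip$. It follows that $p$ divides $2k=v+(k+l)$, and
therefore divides $2\lambda^2=2k\bar k$. Moreover, a common divisor of $p$
and $p'$ divides $v-v'\neq0$, so it has modulus at most $2\rho$. Suppose
there were thirty distinct vectors $p_i$ of length at least $\lambda^{1/10}$.
Comparing exponents of each Gaussian prime, we would obtain
$$
\lambda^3\leq\prod_i\abs{p_i}
\leq\abs{\operatorname{lcm}(p_1,\dots,p_{30})}\prod_{i<j}\abs{\gcd(p_i,p_j)}
\leq2\lambda^2(2\rho)^{435},
$$
which is false for large $\lambda$. So at most thirty vectors $p$ occur.
\end{proof}

We now prove the first part of Theorem~\ref{thm:nodal}. Let
$u=\sum a_ke^{ik\cdot x}$ with $\sum\abs{a_k}^2=1$. By the triangle
inequality we may suppose that the frequencies lie in an arc of angle
$\pi/3$, so that all chords have length at most $\lambda$. In
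$$
\abs{u}^2=\sum_{k,l}a_k\bar a_le^{i(k-l)\cdot x},
$$
the terms with $k,l$ in the same class sum to at most $2$. Let $w$ be the sum
of the other terms. By \eqref{vdc} and Schur's test, applied to the sequence
$(a_k\bar a_l)$ of norm at most one,
$$
\int_0^\ell\abs{w\circ\gamma}^2\,dt
\leq C\sup_v\sum_{\lambda^{1/4}<\abs{k-l}\leq\lambda}(1+\abs{k-l-v})^{-1/2}
\leq C\big(120+(\#\acal)^2\rho^{-1/2}\big).
$$
The right side is bounded, and the first part follows.

The passage to the second part is due to Bourgain and Rudnick \cite{BR15}; we
include a proof. Let $u$ be real and normalized, and put $f=u\circ\gamma$.
Norms in the rest of this section are taken on $(0,\ell)$. By \eqref{vdc},
different classes are almost orthogonal, so that
\begin{equation}\label{almostorth}
\Big\|\sum a_kb_ke^{ik\cdot\gamma}\Big\|_{L^2}^2
\leq2\sum\abs{a_k}^2\norm{b_k}_{L^2}^2+C\lambda^{-1/10}\max_k\norm{b_k}_{C^1}^2
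\end{equation}
for any functions $b_k$. The supremum of
$\abs{\int_0^\ell e^{iv\cdot\gamma}dt}$ over $v\in\ZZ^2\setminus0$ is less than
$\ell$, by \eqref{vdc} and because $v\cdot\gamma$ is never constant. Each
class therefore contributes to $\norm{f}^2_{L^2}$ at least a fixed multiple
of its mass, and $\norm{f}_{L^2}\geq c$. H\"older's inequality and the first
part now give
$$
\norm{f}_{L^1}\geq\norm{f}_{L^2}^3\norm{f}_{L^4}^{-2}\geq c_0>0.
$$

Let $\beta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and for small $\eta>0$
put
$$
b_k=\beta\Big(\frac{k\cdot\gamma'}{\eta\lambda}\Big),\qquad
c_k=\frac{\lambda(1-b_k)}{ik\cdot\gamma'}.
$$
These functions are $O_\eta(1)$ in $C^2$, and $\norm{b_k}^2_{L^2}\leq C\eta$
since the curvature does not vanish. We have $f=g'+r$, where
$$
g=\lambda^{-1}\sum a_kc_ke^{ik\cdot\gamma},\qquad
r=\sum a_k(b_k-\lambda^{-1}c_k')e^{ik\cdot\gamma}.
$$
By \eqref{almostorth}, we can fix $\eta$ so that $\norm{r}_{L^1}\leq c_0/8$
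and $\norm{g}_{L^1}\leq C_1/\lambda$ for large $\lambda$.

Set $L=16C_1/c_0$, and cut $[0,\ell]$ at the points $t_j=t_0+jL/\lambda$ that
lie in it. Averaging over $t_0$ shows that we may arrange
$\sum\abs{g(t_j)}\leq C_1/L$. If $f$ does not change sign on
$I=[t_j,t_{j+1}]$, then
$$
\int_I\abs{f}=\Big|\int_If\Big|\leq\abs{g(t_j)}+\abs{g(t_{j+1})}+\int_I\abs{r}.
$$
These intervals thus contribute at most $c_0/4$ to $\norm{f}_{L^1}$. The two
end pieces contribute $o(1)$, as $\norm{f}_{L^2}$ is bounded. So the
intervals on which $f$ changes sign contribute at least $c_0/2$. By
Cauchy--Schwarz their total length is bounded below, and their number is at
least $c\lambda$. \qed

\section{Quasimodes on a hypersurface}

We turn to Theorem~\ref{thm:main}. From now on $\lambda$ is a large number
with $\lambda^2\in\NN$. We divide $\ZZ^n$ into the shells
$$
A_j=\{k\in\ZZ^n:\ j\leq\lambda^2H(k/\lambda)<j+1\},\qquad j\in\ZZ.
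$$
For the Laplacian on $\torus^n$ these are the sets of lattice points on
spheres. The only fact about their distribution that we need is that they
are sparse.

\begin{lemma}\label{lem:thin}
A ball of radius $R\geq1$ contains at most $CR^{n-4/3}$ points of $A_j$,
uniformly in $j$ and $\lambda$.
\end{lemma}

\begin{proof}
The Hessian of $\varphi(k)=\lambda^2H(k/\lambda)$ is at least $c>0$. Choose an
integer $M$ with $cM^2>2$. Fix $n-2$ coordinates of $k$, and the residues
modulo $M$ of the other two. If one point $k$ of the resulting planar subset
of $A_j$ were a convex combination $\sum t_ik_i$ of others, we would have
$$
\varphi(k)\leq\sum t_i\varphi(k_i)-\frac c2\sum t_i\abs{k_i-k}^2<j.
$$
So the points of this subset in our ball are the vertices of a convex lattice
polygon of perimeter $O(R)$. There are $O(R^{2/3})$ of them \cite{Jarnik}.
\end{proof}

Let $Q\subset\RR^{n-1}$ be a closed cube, $2Q$ its concentric double, and
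$K\subset\RR^n$ a closed ball. For a real function $F$ on $2Q$ we write
$$
\nu(y)=(-\pa F(y),1),\qquad \pi_y(v)=v'+v_n\pa F(y),\quad v=(v',v_n)\in\RR^n.
$$
Thus $\nu$ is normal to the graph of $F$, and $\pi_y(v)$ is the gradient of
the phase $v\cdot(y,F(y))$. We say that $K$ is \emph{transversal} if
$\abs{\nabla H(\xi)\cdot\nu(y)}\geq c_0>0$ on $K\times2Q$. Define the
restriction operator $R:\ell^2(A_j\cap\lambda K)\to L^2(Q)$ by
$$
Ra(y)=\sum_ka_ke^{ik\cdot(y,F(y))}.
$$

\begin{lemma}\label{lem:trace}
Let $K$ be transversal and $\lambda$ large. If $k\in A_j\cap\lambda K$ and
$l\in A_{j'}\cap\lambda K$, with $\abs{j-j'}\leq2\lambda^{1/2}$, then
\begin{equation}\label{nonstat}
\abs{\pi_y(k-l)}\geq c\abs{k-l},\qquad y\in2Q.
\end{equation}
For every cube $Q'\subset Q$ of side $\delta$,
\begin{equation}\label{patch}
\norm{Ra}_{L^2(Q')}^2\leq C\delta^{1/3}\norm{a}_{\ell^2}^2.
\end{equation}
The constants depend only on $H,K,Q,c_0$ and a bound for
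$\norm{F}_{C^{n+1}}$.
\end{lemma}

\begin{proof}
Since $v=(\pi_y(v),0)+v_n\nu(y)$, transversality gives
$$
\abs{v}\leq C\big(\abs{\pi_y(v)}+\abs{v\cdot\nabla H(\xi)}\big),\qquad\xi\in K.
$$
By the mean value theorem, $(k-l)\cdot\nabla H(\xi)=O(\lambda^{-1/2})$ for
some $\xi\in K$. As $\abs{k-l}\geq1$ unless $k=l$, we obtain \eqref{nonstat}.

Next, majorize $1_{Q'}$ by a smooth bump $\phi$ adapted to $2Q'$. Integrating
by parts $n$ times, using \eqref{nonstat}, we find
$$
\Big|\int\phi(y)e^{i(k-l)\cdot(y,F(y))}\,dy\Big|
\leq C\delta^{n-1}(1+\delta\abs{k-l})^{-n}
$$
for $k,l\in A_j\cap\lambda K$. By Lemma~\ref{lem:thin}, the sum of the right
side over $l$ is $O(\delta^{n-1}\delta^{4/3-n})$. Schur's test gives
\eqref{patch}.
\end{proof}

Now take two transversal balls $K_1,K_2$ and two shells $A_{j_1},A_{j_2}$,
and let $R_1,R_2$ be the corresponding restriction operators. For a bounded
function $w$ on $Q$, the interaction between the two families of waves is
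measured by
$$
T(F,w)=R_1^*wR_2.
$$
By \eqref{patch}, $\norm{T(F,w)}\leq C\norm{w}_\infty$. The derivative of
$R_i$ with respect to $F$, in the direction $G$, is $a\mapsto iG\,R_i(k_na_k)$.
Consequently, if $\abs{w}\leq1$ and $\widetilde F$ is close enough to $F$ in
$C^{n+1}$,
\begin{equation}\label{lip}
\norm{T(F,w)-T(\widetilde F,w)}\leq C\lambda\norm{F-\widetilde F}_\infty.
\end{equation}

\subsection{The model case}
We first show that the interaction is small for most members of a linear
family
$$
F_\sigma=F_0+\lambda^{-2/3}\sigma\cdot\Phi,\qquad\sigma\in\RR^m,
$$
where $F_0:2Q\to\RR$ and $\Phi:2Q\to\RR^m$ are smooth. Let $J\geq1$ be an
integer and $p=2^{J+1}$. We assume that
\begin{enumerate}[label=(\roman*)]
\item\label{m1} $\xi_n\neq\xi'_n$ for all $\xi\in K_1$ and $\xi'\in K_2$;
\item\label{m2} $K_1$ and $K_2$ are transversal for $F_0$;
\item\label{m3} for any points $y_1,\dots,y_p\in Q$, and any real polynomial
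$r$ of degree less than $p$, there is $\tau\in\RR^m$ with
$\tau\cdot\Phi(y_i)=r(y_i)$ for all $i$ and $\abs{\tau}\leq C_0\norm{r}$.
\end{enumerate}
Here $\norm{r}$ is a fixed norm on the coefficients.

We shall use Pisier's inequality \cite{Pisier} in the following form. (Its
scalar version is known as type IV superorthogonality \cite{GPRY}.) Let
$\mu$ be a probability measure, let $q\geq4$ be an even integer, and let
$T_\alpha$ be finitely many bounded matrix-valued functions such that
\begin{equation}\label{porth}
\int\Tr\big(T_{\alpha_1}^*T_{\alpha_2}\cdots T_{\alpha_{q-1}}^*T_{\alpha_q}\big)\,d\mu=0
\end{equation}
whenever $\alpha_1,\dots,\alpha_q$ are all distinct. Then, with
$\abs{T}=(T^*T)^{1/2}$,
\begin{equation}\label{pisier}
\int\Tr\Big|\sum T_\alpha\Big|^q\,d\mu\leq C_q\int
\Big(\Tr\big(\textstyle\sum T_\alpha^*T_\alpha\big)^{q/2}
+\Tr\big(\sum T_\alpha T_\alpha^*\big)^{q/2}\Big)\,d\mu,
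\end{equation}
where $C_q$ depends only on $q$.

\begin{proposition}\label{prop:model}
Assume \ref{m1}--\ref{m3}, and let $\abs{w}\leq1$. For large $\lambda$, the
set of $\sigma$ in the unit ball for which
$$
\norm{T(F_\sigma,w)}>\lambda^{-1/p}
$$
has measure at most $C\lambda^{n-J/36}$. The constants are independent of
$j_1,j_2,w$, and depend on $F_0,\Phi$ only through $c_0$, $C_0$ and bounds
for their $C^{n+1}$ norms.
\end{proposition}

\begin{proof}
Let $\mu$ be a probability measure on $\RR^m$ with a Schwartz density that is
positive on the closed unit ball, and with $\hat\mu$ supported in the unit
ball. For even $q\leq p$ put
$$
M(q)=\sup_{\abs{w}\leq1}\int\Tr\abs{T(F_\sigma,w)}^q\,d\mu(\sigma),
$$
the supremum being over measurable functions $w$ of $y$ alone. If
$\abs{\sigma}\leq\lambda^{1/2}$, then $F_\sigma-F_0=O(\lambda^{-1/6})$ in
$C^{n+1}$, so Lemma~\ref{lem:trace} applies uniformly. The remaining
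$\sigma$ have $\mu$-measure $O(\lambda^{-\infty})$, and all our traces are
polynomially bounded in $\lambda$, so these $\sigma$ contribute
$O(\lambda^{-\infty})$ to every integral below. In particular, since our
matrices have size $O(\lambda^{n-1})$ by Lemma~\ref{lem:thin},
\begin{equation}\label{base}
M(2)\leq C\lambda^{n-1}.
\end{equation}
We claim that for $q=4,8,\dots,p$,
\begin{equation}\label{doubling}
M(q)\leq C\lambda^{-1/36}M(q/2)+O(\lambda^{-\infty}).
\end{equation}
Granting this, we get $M(p)\leq C\lambda^{n-1-J/36}$, and the proposition
follows from Chebyshev's inequality.

To prove \eqref{doubling}, divide $Q$ into congruent cubes $Q_\alpha$ whose
side $\delta$ is comparable to $\lambda^{-1/(3q)}$. They fall into $2^{n-1}$
families, in each of which the cubes are at distance at least $\delta$ from
one another. By the triangle inequality we may suppose that $w$ is supported
in one family. Let $1_\alpha$ be the indicator function of $Q_\alpha$, and
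put $T_\alpha=T(F_\sigma,1_\alpha w)$. We regard these as square matrices
indexed by the union of the two sets of frequencies.

We first verify \eqref{porth}. As a function of $\sigma$, the trace there is
a superposition of exponentials $e^{i\sigma\cdot\zeta}$, with
$$
\zeta=\lambda^{-2/3}\sum_{i=1}^qb_i\Phi(y_i),\qquad y_i\in Q_{\alpha_i}.
$$
Each $b_i$ has the form $\pm(k_n-l_n)$ with $l\in\lambda K_1$ and
$k\in\lambda K_2$, so $\abs{b_i}\geq c\lambda$ by \ref{m1}. The polynomial
$$
r(y)=\prod_{i=2}^q\frac{(y-y_i)\cdot(y_1-y_i)}{\abs{y_1-y_i}}
$$
has degree $q-1$ and bounded coefficients. It vanishes at $y_2,\dots,y_q$,
and $r(y_1)\geq\delta^{q-1}$. Choosing $\tau$ as in \ref{m3}, we find
$$
C\abs{\zeta}\geq\abs{\tau\cdot\zeta}=\lambda^{-2/3}\abs{b_1}\,r(y_1)
\geq c\lambda^{1/3}\delta^{q-1}\geq c'\lambda^{1/(3q)}.
$$
Hence $\abs{\zeta}>1$ for large $\lambda$, and \eqref{porth} follows from the
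support of $\hat\mu$.

It remains to estimate the right side of \eqref{pisier}. Put
$G=\sum T_\alpha^*T_\alpha$. For $\abs{\sigma}\leq\lambda^{1/2}$,
\eqref{patch} gives
$$
T_\alpha^*T_\alpha
=R_2^*1_\alpha\bar w\,(1_\alpha R_1R_1^*1_\alpha)\,w1_\alpha R_2
\leq C\delta^{1/3}R_2^*1_\alpha R_2.
$$
Summing over $\alpha$, we get $\norm{G}\leq C\delta^{1/3}$. Therefore
$$
\Tr G^{q/2}\leq C\delta^{q/12}\Tr G^{q/4}\leq C\lambda^{-1/36}\Tr G^{q/4}.
$$
On the other hand, $G$ is the average of $\abs{T(F_\sigma,w_\epsilon)}^2$
over all choices of signs in $w_\epsilon=\sum\epsilon_\alpha1_\alpha w$. The
function $X\mapsto\Tr X^{q/4}$ is convex on non-negative matrices, and
$\abs{w_\epsilon}\leq1$. So
$$
\int\Tr G^{q/4}\,d\mu\leq M(q/2).
$$
The same argument applies to $\sum T_\alpha T_\alpha^*$, with $R_1$ and $R_2$
exchanged. Now \eqref{pisier} yields \eqref{doubling}.
\end{proof}

\subsection{The general case (proof of Theorem~\ref{thm:main})}
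We take
$$
J=36(n+2N+6),\qquad d=p=2^{J+1}.
$$
We shall define the exceptional set by linearizing the family, and then
deduce \eqref{main} from Theorem~\ref{thm:open}.

We begin by checking that \ref{hypC} implies \ref{m3} locally, with
$\Phi=\pa_sF(\cdot,s)$. Recall Kergin's interpolation formula
\cite{Micchelli}. Given points $y_1,\dots,y_p$ of a cube, not necessarily
distinct, and a smooth function $g$, the polynomial
$$
\mathcal Kg(y)=\sum_{j=0}^{p-1}\int_{\Delta_j}
g^{(j)}(t_1y_1+\dots+t_{j+1}y_{j+1})(y-y_1,\dots,y-y_j)\,dt
$$
has degree less than $p$ and agrees with $g$ at each $y_i$. Here $\Delta_j$
is the standard $j$-simplex, of volume $1/j!$. As the $y_i$ tend to $y_0$ and
$s$ tends to $s_0$, the linear map
$\tau\mapsto\mathcal K(\tau\cdot\pa_sF(\cdot,s))$ tends to the Taylor map of
order $p-1$ at $(y_0,s_0)$, which is onto by \ref{hypC}. So it has a
uniformly bounded right inverse when the $y_i$ and $s$ are near $y_0$ and
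$s_0$. This is \ref{m3}.

Let $S_0\subset\RR^m$ denote a closed ball. Call $(K_1,K_2,Q,S_0)$
\emph{admissible} if these four sets have rational centers and sizes,
$2Q\times2S_0\subset U\times S$, and \ref{m1}--\ref{m3} hold for
$F_0=F(\cdot,s)$ and $\Phi=\pa_sF(\cdot,s)$, uniformly in $s\in2S_0$. For
each $Q$ fix a nonzero $\psi\in C_c^\infty$ supported in $Q$, with
$0\leq\psi\leq1$. For an admissible quadruple, write
$T(s)=T(F(\cdot,s),\psi)$; this operator also depends on $\lambda,j_1,j_2$.

For $s_*\in\frac32S_0$ and $\abs{\sigma}\leq1$, the function
$F(\cdot,s_*+\lambda^{-2/3}\sigma)$ differs from its linearization in
$\sigma$ by $O(\lambda^{-4/3})$ in $C^{n+1}$. By \eqref{lip}, the
corresponding operators differ by $O(\lambda^{-1/3})$. Covering $\frac32S_0$
by $O(\lambda^{2m/3})$ balls of radius $\lambda^{-2/3}$ and applying
Proposition~\ref{prop:model} in each, we see that
$$
\{s\in\tfrac32S_0:\norm{T(s)}>2\lambda^{-1/p}\}
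$$
has measure $O(\lambda^{n-J/36})$. By \eqref{lip} again, this set contains
the $\lambda^{-2}$-neighborhood of
$$
X(\lambda,j_1,j_2)=\{s\in S_0:\norm{T(s)}>3\lambda^{-1/p}\}.
$$
Hence $X(\lambda,j_1,j_2)$ is covered by $O(\lambda^{2m+n-J/36})$ balls of
radius $\lambda^{-2}$. Taking all $\abs{j_1},\abs{j_2}\leq\lambda^{3/2}$, the
sum of the $(m-N)$th powers of the radii is
$$
O(\lambda^{3+2N+n-J/36})=O(\lambda^{-3}),
$$
which is summable over $\lambda^2\in\NN$. So the set of $s$ that lie in
infinitely many of the sets $X(\lambda,j_1,j_2)$ has dimension at most $m-N$.
Let $\ecal_1$ be the union of these sets over the countably many admissible
quadruples. For $s\in S_0\setminus\ecal_1$ we then have
\begin{equation}\label{crosssmall}
\max_{\abs{j_1},\abs{j_2}\leq\lambda^{3/2}}\norm{T(s)}\longrightarrow0
\quad\text{as }\lambda\to\infty.
\end{equation}

We must also discard cylinders. Let $\ecal_2$ be the set of $s$ for which
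there are a rational point $y\in U$ and a unit vector $e\in\RR^{n-1}$ with
$$
(e\cdot\pa_y)^jF(y,s)=0,\qquad 2\leq j\leq d.
$$
By \ref{hypC} these equations have independent differentials in $s$. For each
$y$ they thus define a submanifold of $\mathbb S^{n-2}\times S$ of dimension
$m+n-1-d\leq m-N$. So $\dim\ecal_2\leq m-N$. If $s\notin\ecal_2$, no nonzero
constant vector is tangent to $\Sigma_s$ throughout an open subset. We set
$\ecal=\ecal_1\cup\ecal_2$.

Now fix $s\notin\ecal$, $\Gamma$ and $V$, write $F=F(\cdot,s)$, and suppose
that \eqref{main} fails. Then there is a sequence $h\to0$, with functions
$u=u_h$, such that
$$
\norm{u}=1,\qquad\norm{u}_{L^2(\Gamma)}\to0,\qquad h^{-2}\norm{Pu}\to0.
$$
Choose $\lambda$ with $\lambda^2\in\NN$ and $\abs{\lambda^2-h^{-2}}\leq1$. By
\ref{hypA},
$$
\abs{\lambda^2H(k/\lambda)-h^{-2}H(hk)}\leq C(1+h^2\abs{k}^2)\leq C'(1+\abs{H(hk)}).
$$
Since $h^{-2}H(hD)u$ is bounded in $L^2$, the components $u_j$ of $u$ with
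frequencies in $A_j$ satisfy $\sum(1+j^2)\norm{u_j}^2\leq C$. By
Cauchy--Schwarz,
\begin{equation}\label{ellone}
\sum_j\norm{u_j}\leq C,\qquad
\sum_{\abs{j}>\lambda^{1/2}}\norm{u_j}\leq C\lambda^{-1/4}.
\end{equation}
Put
$$
u^\sharp=\sum_{\abs{j}\leq\lambda^{3/2}}u_j,\qquad
u^\flat=\sum_{\abs{j}\leq\lambda^{1/2}}u_j.
$$
If $k\in A_j$ and $\abs{j}>\lambda^{3/2}$, then
$1+\abs{k}\leq C\lambda^{-1/2}\abs{j}$. Hence $u-u^\sharp\to0$ in $H^1$, and
by the trace theorem $u^\sharp\to0$ in $L^2$ on compact subsets of $\Gamma$.

After passing to a subsequence, the measures
$\sum\abs{\hat u(k)}^2\delta_{k/\lambda}$ converge weakly to a probability
measure on the compact, strictly convex hypersurface $\{H=0\}$. Let $\theta$
be a point of its support, and let $\omega=\nabla H(\theta)\neq0$ be the
frequency vector of the corresponding invariant torus. As $s\notin\ecal_2$,
there is a point $(y_0,F(y_0))\in\Gamma$ with $\omega\cdot\nu(y_0)\neq0$. By
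strict convexity, the line $\theta+\RR\nu(y_0)$ meets $\{H=0\}$ in exactly
one other point $\theta^*$, the reflection of $\theta$. Moreover
$$
\nabla H(\theta^*)\cdot\nu(y_0)\neq0,\qquad\theta^*_n\neq\theta_n.
$$
We may therefore choose an admissible quadruple in which $\theta$,
$\theta^*$, $y_0$ and $s$ are interior points of $K_1$, $K_2$, $Q$ and $S_0$
respectively, and such that the graph over $Q$ lies in $\Gamma$.

On $\{H=0\}$, the function $\xi\mapsto\pi_{y_0}(\xi-\theta)$ vanishes only at
$\theta$ and $\theta^*$. So after shrinking $Q$ we can find $c,\eta_0>0$ with
$B(\theta,\eta_0)\subset K_1$ and
\begin{equation}\label{far}
\abs{\pi_y(\xi-\xi')}\geq c\quad\text{if }y\in Q,\
\xi'\in B(\theta,\eta_0),\ \abs{H(\xi)}\leq\eta_0,\ \xi\notin K_1\cup K_2.
\end{equation}
Let $\eta<\eta_0$, to be fixed below. Take a real
$\chi\in C_c^\infty(B(\theta,\eta))$ with $\abs{\chi}\leq1$ and
$\chi(\theta)=1$, and set
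$$
v=\chi(D/\lambda)u^\flat,\qquad z=\chi(D/\lambda)^2u^\flat,\qquad
\kappa(k)=\int\psi(y)e^{ik\cdot(y,F(y))}\,dy.
$$
By \eqref{patch} and \eqref{ellone}, $z$ is bounded in $L^2$ on the graph
over $Q$. Since $u^\sharp$ tends to zero there,
\begin{equation}\label{pairing}
\int\psi(y)\,(u^\sharp\bar z)(y,F(y))\,dy
=\sum_{k,l}\kappa(k-l)\,\widehat{u^\sharp}(k)\,\overline{\hat z(l)}
\longrightarrow0.
\end{equation}

We split this sum according to the position of $k/\lambda$. The terms with
$k/\lambda\notin K_1\cup K_2$ contribute $O(\lambda^{-\infty})$, by
\eqref{far} and nonstationary phase. The terms with $k/\lambda\in K_2$ are
the cross terms. Decomposing both factors into shells, we see from
\eqref{crosssmall} and \eqref{ellone} that they contribute $o(1)$. In the
terms with $k/\lambda\in K_1$ we may replace $u^\sharp$ by $u^\flat$, at a
cost of $O(\lambda^{-1/4})$, by \eqref{patch} and \eqref{ellone}. For the
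pairs that now remain, \eqref{nonstat} applies, and gives
\begin{equation}\label{decay}
\abs{\kappa(k-l)}\leq C(1+\abs{k-l})^{-n-2},
\end{equation}
with $C$ independent of $\eta$. By Schur's test, we may then replace the
factor $\chi(l/\lambda)^2$ by $\chi(k/\lambda)\chi(l/\lambda)$, with an error
$O_\eta(\lambda^{-1})$. Thus \eqref{pairing} becomes
\begin{equation}\label{near}
\sum_{k,l}\kappa(k-l)\,\hat v(k)\,\overline{\hat v(l)}\longrightarrow0.
\end{equation}

Finally, we transport this information along the flow to an open set. Fix a
non-negative $\varrho\in C_c^\infty(\RR)$ of integral one, let
$\hat\varrho(\tau)=\int e^{it\tau}\varrho(t)\,dt$, and consider
\begin{align*}
W(v)&=\iint\abs{v((y,F(y))+t\omega)}^2\psi(y)\varrho(t)\,dy\,dt\\
&=\sum_{k,l}\kappa(k-l)\,\hat\varrho((k-l)\cdot\omega)\,
\hat v(k)\,\overline{\hat v(l)}.
\end{align*}
By transversality, $(y,t)\mapsto(y,F(y))+t\omega$ is a local diffeomorphism.
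Hence $W(v)\geq c\norm{v}^2_{L^2(\ocal)}$ for a ball $\ocal$ and a constant
$c>0$, neither of which depends on $\eta$. If $k$ and $l$ are frequencies of
$v$, the mean value theorem gives
$$
\abs{(k-l)\cdot\omega}\leq C\big(\eta\abs{k-l}+\lambda^{-1/2}\big).
$$
Using this with \eqref{decay} and Schur's test to compare $W(v)$ with
\eqref{near}, we obtain
\begin{equation}\label{openbound}
\norm{v}^2_{L^2(\ocal)}\leq C\eta\norm{v}^2+o(1),
\end{equation}
with $C$ independent of $\eta$.

The function $\tilde v=\chi(D/\lambda)u$ differs from $v$ by $o(1)$ in $L^2$.
It satisfies $h^{-2}\norm{P\tilde v}\to0$, because
$[V,\chi(D/\lambda)]=O_\eta(\lambda^{-1})$. Theorem~\ref{thm:open} and
\eqref{openbound} therefore give
$$
\norm{\tilde v}^2\leq C\eta\norm{\tilde v}^2+o(1),
$$
where $C$ is still independent of $\eta$. Fixing $\eta<1/(2C)$, we conclude
that $\norm{\tilde v}\to0$. But $\norm{\tilde v}^2$ converges to the integral
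of $\chi^2$ against the limit measure, and this is positive because $\theta$
lies in the support of that measure. This contradiction proves
\eqref{main}. \qed

\end{document}
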